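\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\sint}{int}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Regularity in convex domains]{Regularity of free boundary minimal surfaces in convex domains}
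\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an Allard-type theorem for free-boundary varifolds of any dimension and codimension, in domains locally modelled on an arbitrary convex set. A varifold close to a horizontal plane is a bi-H\"older manifold with boundary. If the model is a cylinder the varifold is a Lipschitz graph, and need not be $C^1$. If the model is polyhedral the graph is $C^{1,\alpha}$. We also characterize horizontal planes by their density, and obtain sharp bounds for the singular set of relative perimeter minimizers.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A surface $M^n$ in a domain $\Omega\subset\R^{n+k}$ is minimal with free boundary if it is critical for area when its boundary may slide along $\del\Omega$. This paper concerns the regularity of $M$ when all one knows about $\Omega$ is that it is convex, possibly after a $C^2$ change of coordinates. The basic example is the interface of an isoperimetric region in a convex body.

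Allard's theorem \cite{All} gives interior regularity near a multiplicity-one plane. Gr\"uter and Jost \cite{GJ} extended it up to a $C^2$ boundary, and Gr\"uter \cite{Gr} deduced that minimizing hypersurfaces are regular outside a set of dimension $n-7$. Surfaces in three-dimensional wedges were studied by Simon \cite{Si:cap} and by Hildebrandt and Sauvigny \cite{HS}. The closest work to ours is that of Edelen and Li \cite{EL}. They consider a $C^2$ perturbation of a convex polyhedral cone $K\times\R$, and show that a free-boundary varifold close to the ``horizontal'' plane $K\times\{0\}$ is a $C^{1,\alpha}$ graph. Their theorem has two restrictions. The model must have finitely many faces, and the constants depend on them. Also, unless $\del\Omega$ is smooth, $M$ must have codimension one in Euclidean space or in a submanifold \cite[Section 8]{EL}.

Since then Mazurowski and Wang \cite{MW} have developed min-max theory in wedge-shaped manifolds, and Edelen and Li \cite{EL2} have proved $C^{2,\alpha}$ estimates for the linear Neumann problem in non-obtuse polyhedra. Beyond polyhedra, Leonardi and Vianello showed that minimizers avoid the vertices of a convex set in $\R^3$ \cite{LV}, and proved a monotonicity formula under a visibility condition \cite{LV2}. We know of no earlier $\eps$-regularity theorem at a general convex boundary, even for minimizing surfaces in $\R^3$.

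\vspace{3mm}

Our main result removes both restrictions. Here is a qualitative version. Theorem \ref{thm:main} allows curved domains and bounded mean curvature, and gives estimates.

\begin{theorem}\label{thm:teaser}
Let $\Omega_i\ni0$ be closed convex sets converging to $K\times\R^k$, where $K\subset\R^n$ has non-empty interior. Let $M_i$ be stationary integral $n$-varifolds in $B_1$ with free boundary in $\Omega_i$, and suppose $M_i\to[K\times\{0\}]$. Then for large $i$:
\begin{enumerate}
\item $\spt M_i\cap B_{1/4}$ is a manifold with boundary, with charts that are bi-H\"older of exponent tending to $1$;
\item if $\Omega_i=K_i\times\R^k$, it is a graph over $K_i$ with Lipschitz constant tending to $0$;
\item if $\Omega_i=K\times\R^k$ is a polyhedral cone, the graphs tend to $0$ in $C^{1,\alpha}$.
\end{enumerate}
\end{theorem}

The graphs in (2) need not be $C^1$, and in (1) there is no bound on the slope (Examples \ref{ex:notC1}, \ref{ex:slope}). Part (3) with $k=1$ is the theorem of \cite{EL}.

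The theorems of Allard and Gr\"uter--Jost can be stated with a hypothesis on density alone. As observed in \cite{EL}, at a corner one lacks the description of low-density cones needed for this. We supply it. Write $\Theta_C$ for the fraction of the unit ball occupied by a cone $C$.

\begin{theorem}\label{thm:density}
Let $C\subset\R^{n+k}$ be a closed convex cone with non-empty interior. Let $M$ be a stationary integral $n$-varifold in $B_1$ with free boundary in $C$, and $0\in\spt M$. Then $\mu_M(B_1)\geq\Theta_C\omega_n$. There is a $\delta(C)>0$ so that if $\mu_M(B_1)\leq(\Theta_C+\delta)\omega_n$, then after a rotation $C=K\times\R^k$ and $\spt M\cap B_{1/4}$ is a Lipschitz graph over $K$.
\end{theorem}

We apply the main theorem to minimizing hypersurfaces. A point of the interface is called singular if no blow-up there is a horizontal plane; in polyhedral domains this is the notion used in \cite{EL}. Section \ref{sec:minz} has the precise definitions.

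\begin{theorem}[Partial regularity]\label{thm:partial}
Let $\Omega$ be a domain of convex type in a smooth Riemannian $(n+1)$-manifold, and let $U\subset\Omega$ be a relative perimeter minimizer or isoperimetric region. Near each non-singular point the interface of $U$ is a $C^{0,\beta}$ manifold with boundary, for every $\beta<1$. Moreover:
\begin{enumerate}
\item $\dim\sing U\leq n-3$, and $\sing U=\emptyset$ if $n\leq2$;
\item for every $n\geq3$ equality holds for some minimizer in a polyhedral cone;
\item $\dim\sing U\leq n-7$ if $\Omega$ is locally polyhedral with dihedral angles $\leq\pi/2$.
\end{enumerate}
\end{theorem}

For polyhedral domains the bound in \cite{EL} is $n-2$, and it was noted in \cite{LV,Vi} that \cite{LV} improves this to $n-3$. What is new in (1) is the class of domains. Vianello \cite{Vi} found minimizers through the vertex of a circular cone for $n\geq4$. Part (2) shows that a minimizer can pass through a vertex already when $n=3$, as conjectured in \cite{LV}. The example is a flat plane, so it says nothing about the size of the set of non-manifold points. Part (3) was conjectured in \cite{EL}, where the missing ingredient was identified as an eigenvalue bound. That bound is now proved in \cite{EL2}, and we carry out the remaining steps.

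\vspace{3mm}

From \cite{EL} we take the use of a trace inequality and Moser iteration to control the height, the blow-up to a Neumann problem, and the idea of giving up finitely many scales. In a general convex domain this is not enough. The linear theory gives only a gradient bound \cite{Maz}, so the excess does not decay at a uniform rate, and no monotonicity formula is available at general boundary points. We use two other arguments. The first shows that flatness persists to all scales, by induction on the number of directions in which the domain almost splits. It is in the spirit of the transformation theorem of Cheeger, Jiang and Naber \cite{CJN}. The second is a two-point maximum principle on $\spt M\times\spt M$, modelled on the method of Ishii and Lions \cite{IL}; see \cite{AC} for such arguments at a convex boundary. Maximum principles have been used in other ways to prove interior Allard-type theorems \cite{Sav,DGS}.

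\section{Notation and preliminaries}

\subsection{Notation}
Fix $n,k\geq1$, and write points as $z=(x,y)\in\R^n\times\R^k$. We identify $\R^n$ with $\R^n\times\{0\}$. The projections to a subspace $V$ and its complement are $\pi_V,\pi_V^\perp$, and $d_A$ is the distance to a set $A$. For a closed convex set $C\ni0$, let $L(C)$ be the largest subspace contained in $C$. It is the orthogonal complement of the outer normals of $C$. We write $T_zC$ for the tangent cone. Convex sets converge in the local Hausdorff sense, and then limits of outer normals are outer normals.

A \emph{$C^{0,\beta}$ manifold with boundary} is a set locally homeomorphic to open subsets of a closed half-space, by maps which are $C^{0,\beta}$ together with their inverses.

\subsection{Domains}
We write $\Omega=\Phi(\Omega^0)\in\cD(\kappa,\Lambda)$ if $\Omega=\Phi(\Omega^0\cap B_2)\cap B_1$, where the \emph{model} $\Omega^0\ni0$ is closed, convex and contains a ball $B_\kappa(w_0)\subset B_1$, and where $\Phi\in C^2(B_2;\R^{n+k})$ satisfies
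\[
\Phi(0)=0,\qquad D\Phi(0)=\mathrm{Id},\qquad |D^2\Phi|\leq\Lambda.
\]
All constants may depend on $n,k,\kappa$, and $\Lambda$ is always small in terms of these. The boundary $\del\Omega$ is taken in $B_1$. A \emph{normal} at $z=\Phi(w)\in\del\Omega$ is a unit vector $\nu$ with $\nu\cdot D\Phi(w)(w'-w)\leq0$ for all $w'\in\Omega^0$. The set of pairs $(z,\nu)$ is closed. Setting $Z(z)=w_0-z$, Taylor's theorem gives
\begin{equation}\label{eqn:convex}
\nu\cdot Z(z)\leq-\kappa/2,\qquad \nu\cdot(z'-z)\leq c\Lambda|z'-z|^2\quad\forall z'\in\Omega.
\end{equation}

If $z=\Phi(w)\in\Omega$ and $r\leq1-|z|$, then $r^{-1}(\Omega-z)\cap B_1$ lies in $\cD(\kappa/8,2\Lambda r)$, with model $r^{-1}D\Phi(w)(\Omega^0-w)$. This is because $\Omega^0\supset B_{t\kappa}(w+t(w_0-w))$ for $0<t\leq1$. If $z=0$ we get $\cD(\kappa,\Lambda r)$, and the models $\Omega^0/r$ increase as $r$ decreases. We change center only a bounded number of times.

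\subsection{Varifolds}
We follow \cite{Si:gmt}. Let $M$ be an integral $n$-varifold in $B_1$, with mass measure $\mu=\mu_M$ and support $\Sigma\subset\Omega$. We write $\nabla$ for the tangential gradient, and $\theta_M(z,r)=\mu(B_r(z))/(\omega_nr^n)$. A field $X\in C^1_c(B_1;\R^{n+k})$ is \emph{inward} if $X\cdot\nu\leq0$ for every normal, and \emph{tangential} if $X\cdot\nu=0$. We say $M$ has \emph{free boundary in $\Omega$} and mean curvature at most $\Lambda$, written $M\in\cF(\Omega,\Lambda)$, if
\begin{equation}\label{eqn:fb}
\delta M(X)\leq\Lambda\int|X|\,d\mu\qquad\text{for all inward }X.
\end{equation}
Stationary means $\Lambda=0$. For a smooth surface, the boundary condition in \eqref{eqn:fb} says that the outer conormal is a normal of $\Omega$. Minimizers satisfy \eqref{eqn:fb} (Lemma \ref{lem:minz}).

If \eqref{eqn:fb} is only assumed for tangential $X$, we write $M\in\cF^{tan}(\Omega,\Lambda)$. This is the condition used in \cite{GJ,EL}. The two agree when $\del\Omega$ is $C^2$ and $\mu(\del\Omega)=0$. They differ at corners: in an obtuse planar sector, a ray from the vertex close to one side lies only in $\cF^{tan}$. So that our theorem includes that of \cite{EL}, we work in two settings.
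\begin{itemize}
\item[(I)] $\Omega\in\cD(\kappa,\Lambda)$ and $M\in\cF(\Omega,\Lambda)$.
\item[(II)] $\Omega\in\cD(\kappa,\Lambda)$, $M\in\cF^{tan}(\Omega,\Lambda)$, and $\Omega^0$ is the image of a fixed polyhedral cone under an affine map of bounded distortion. Constants may depend on this cone. Here we only use planes $V$ for which $V^\perp$ is orthogonal to all normals of $\Omega^0$ in $B_2$.
\end{itemize}

\subsection{Flatness}
For an $n$-plane $V$ and a subspace $W$ set
\begin{align*}
\bh(V,z,r)&=r^{-1}\sup\{|\pi_V^\perp(z'-z)|:z'\in\Sigma\cap B_r(z)\},\\
\bq(W,z,r)&=\sup\{|\pi_W\nu|:\nu\text{ is a normal at a point of }\del\Omega\cap B_r(z)\},
\end{align*}
with $\sup\emptyset=0$. For $z\in\Sigma$ we say $M$ is \emph{$\eps$-flat in $B_r(z)$} (over $V$) if $\bh(V,z,r)$, $\bq(V^\perp,z,r)$ and $\Lambda r$ are at most $\eps$, and
\begin{equation}\label{eqn:mass}
\mu(B_r(z))\leq\tfrac74\haus^n\big((z+V)\cap\Omega\cap B_r(z)\big).
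\end{equation}

\section{Main theorem}

For a convex cone $K\subset\R^n$, Proposition \ref{prop:linear} defines an exponent $\alpha(K)\in(0,1]$. If $K$ is polyhedral we put $\alpha_*(K)=\min_{x\in K}\alpha(T_xK)>0$.

\begin{theorem}[Allard-type regularity]\label{thm:main}
Given $\kappa,\beta\in(0,1)$ there are $\delta(n,k,\kappa,\beta)>0$ and $c(n,k,\kappa)$ with the following property. Let $\Omega=\Phi(\Omega^0)\in\cD(\kappa,\Lambda)$ and $M\in\cF(\Omega,\Lambda)$ satisfy
\begin{gather}
E:=\int_{B_1}|y|^2d\mu+\Lambda^2\leq\delta^2,\qquad \bq(\{0\}\times\R^k,0,1)\leq\delta,\label{eqn:hyp1}\\
\mu(B_1)\leq\tfrac74\haus^n(\R^n\cap\Omega),\qquad\Sigma\cap B_{1/2}\neq\emptyset.\label{eqn:hyp2}
\end{gather}
\begin{enumerate}
\item In $B_{1/2}$, $\Sigma$ is a $C^{0,\beta}$ manifold with boundary $\Sigma\cap\del\Omega$. Its interior is a $C^{1,\beta}$ submanifold of multiplicity one, and its boundary carries no mass.
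\item If $\Omega^0=K\times\R^k$, there is a $u:K\cap B^n_{1/2}\to\R^k$ with
\[
\Phi^{-1}(\Sigma)\cap B_{1/2}=\graph(u)\cap B_{1/2},\qquad |u|_{C^{0,1}}\leq cE^{1/2}.
\]
\item If moreover $K$ is a polyhedral cone and $0<\alpha<\alpha_*(K)$, then $|u|_{C^{1,\alpha}}\leq cE^{1/2}$, with $\delta,c$ now depending also on $K,\alpha$. In this case the graph and its estimate exist under the weaker assumption $M\in\cF^{tan}(\Omega,\Lambda)$.
\end{enumerate}
\end{theorem}

\begin{remark}
In (2) and (3) we have $\bq\leq c\Lambda$, so the hypothesis on $\bq$ can be dropped. Since $k$ is arbitrary, the theorem applies in smooth ambient manifolds by isometric embedding, as in Section \ref{sec:minz}. We do not know whether the charts in (1) can be made bi-Lipschitz.
\end{remark}

\begin{example}[Part (2) is sharp]\label{ex:notC1}
Let $K\subset\R^2$ be unbounded and convex, with $0\in\del K$ and with corners dense in $\del K$. Minimize the area of $BV$ graphs over $K\cap B_2^2$, with Dirichlet data $\eps x_1$ on $K\cap\del B_2^2$ in the usual relaxed sense. The subgraph minimizes relative perimeter, and (2) applies for small $\eps$. The minimizer $u$ is not constant, because moving a constant towards $\eps x_1$ lowers the boundary term to first order. Suppose $u$ were $C^1$ up to $\del K$ near $0$. The Neumann condition would force $Du=0$ at each corner, hence along $\del K$. Extending $u$ by a constant would then give a $C^1$ weak solution of the minimal surface equation, contradicting analyticity.

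This $K$ also shows that $\cF^{tan}$ is too large a class for (1) and (2). If $\sigma$ is a short chord joining two corners, then $[K\times\{0\}]+[\sigma\times\R]$ lies in $\cF^{tan}$ and satisfies \eqref{eqn:hyp1}, \eqref{eqn:hyp2}.
\end{example}

\begin{example}[No slope bound in (1)]\label{ex:slope}
Fix $\eps>0$. Take convex wedges $\Omega_i\to\{x_1\geq0\}$ in $\R^3$ whose common edge is spanned by $(0,1,\eps)$. Minimize relative perimeter among sets equal to $\{y<0\}$ outside $B_2$. The interfaces converge to $\{x_1\geq0,\,y=0\}$, so the hypotheses eventually hold for any $\delta$. Each interface must cross the edge near $0$. By Theorem \ref{thm:partial} it is orthogonal to the edge there, so it has slope $1/\eps$.
\end{example}

\subsection{Outline of proof}
Section \ref{sec:first} proves a Sobolev inequality and a height bound in both settings. They imply that after vertical rescaling, $\Sigma$ converges \emph{uniformly up to the boundary} to a Neumann harmonic graph. Sections \ref{sec:linear} and \ref{sec:decay} turn this into decay at those scales where the domain is nearly conical. By convexity this covers all but boundedly many scales, and iterating gives (1) and (3).

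For (2) we maximize, over pairs of points of $\Sigma$, the vertical separation minus a concave function of the horizontal separation. If the maximizing pair is not steep, the second derivative test gives a contradiction. Convexity is what makes this test valid at $\del\Omega$. If the pair is steep, a blow-up around it gives a discontinuous harmonic function, which is again impossible.

\section{First variation, mass control}\label{sec:first}

The results of this section hold in both settings. Put $\chi=(n+1)/n$.

\begin{prop}\label{prop:sobolev}
We have
\begin{equation}\label{eqn:lower}
\mu(B_r(z))\geq r^n/c\qquad\text{for }z\in\Sigma,\ B_r(z)\subset B_1.
\end{equation}
If $\mu(B_1)\leq2\omega_n$ and $\theta<1$, then
\begin{equation}\label{eqn:sobolev}
\|f\|_{L^\chi(\mu)}\leq c(\theta)\int|\nabla f|+|f|\,d\mu\qquad\forall f\in C^1_c(B_\theta).
\end{equation}
In setting (I), $\int\phi\,d\|\delta M\|\leq c\int\phi+|\nabla\phi|\,d\mu$ for all non-negative $\phi\in C_c^1(B_1)$. In setting (II), $\mu(B_r(z))\leq c(\theta)\mu(B_1)r^n$ for $z\in\Sigma\cap B_\theta$ and $r\leq1-\theta$.
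\end{prop}

\begin{proof}[Proof in setting (I)]
If $|X|\leq\phi$, then $X+2\kappa^{-1}\phi Z$ is inward by \eqref{eqn:convex}. Inserting it in \eqref{eqn:fb} bounds $\|\delta M\|$ as claimed. The Sobolev inequality for integral varifolds (\cite[Section 7]{All}, \cite{MS}; see also \cite[Section 11]{EL}) now bounds $\|f\|_{L^{n/(n-1)}}$ by $c\int|\nabla f|+|f|$. Interpolation gives \eqref{eqn:sobolev}, with no need for the mass bound or for $\theta$. If $0\in\Sigma$, it follows that $m(r)=\mu(B_r)>0$ satisfies $m^{1/\chi}\leq c(m+m')$ a.e. Hence $m(1)\geq1/c$, and \eqref{eqn:lower} follows by rescaling.
\end{proof}

\begin{proof}[Proof in setting (II)]
The need for codimension one in \cite{EL} comes from estimating $\|\delta M\|$. We avoid that estimate. Write $\Omega^0=\bigcap_jH_j$, where the hyperplanes $\del H_j$ have a common point. Fix $z=\Phi(w)\in\Sigma$ and let $d_j=d(w,\del H_j)$. For $r<1-|z|$ put
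\[
b(r)=r+\sum_{j:\,d_j\leq2r}d_j/r,\qquad\text{so that}\quad b\leq c,\quad\int_0^1b(r)\frac{dr}r\leq c.
\]
Let $\bar w$ be the point of $\bigcap_{d_j\leq2r}\del H_j$ nearest to $w$. By linear algebra $|w-\bar w|\leq crb(r)$. The field $Y(\Phi(w'))=D\Phi(w')(w'-\bar w)$ is tangential in $B_r(z)$, and there
\[
|DY-\mathrm{Id}|\leq cb,\qquad|Y(z')-(z'-z)|\leq crb.
\]
Let $\zeta$ be a non-increasing cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $f\geq0$ set $J(r)=\int f\,\zeta(|z'-z|/r)\,d\mu(z')$. Testing with $f\zeta Y$ gives
\[
(n-cb)J\leq(1+cb)\,rJ'+cr\int_{B_r(z)}|\nabla f|\,d\mu.
\]
We divide by $1+cb$ and integrate. For $s\leq r$ this yields
\begin{equation}\label{eqn:mono}
s^{-n}\int_{B_{s/2}(z)}f\,d\mu\leq cr^{-n}\int_{B_r(z)}f\,d\mu+c\int_0^rt^{-n}\int_{B_t(z)}|\nabla f|\,d\mu\,dt.
\end{equation}
Taking $f=1$ gives the upper mass bound. It also gives \eqref{eqn:lower}, since the density is at least $1$ on a dense subset of $\Sigma$.

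Now take $r=(1-\theta)/2$ and let $s\to0$. The right side of \eqref{eqn:mono} then bounds $f(z)/c$ for $\mu$-a.e.\ $z\in B_\theta$. By Minkowski's inequality and the upper mass bound, the function $z\mapsto t^{-n}\int_{B_t(z)}|\nabla f|$ has $L^\chi$ norm at most $ct^{-n/(n+1)}\int|\nabla f|$. This is integrable in $t$, and \eqref{eqn:sobolev} follows.
\end{proof}

\begin{corollary}\label{cor:height}
Suppose $\mu(B_1)\leq2\omega_n$. Let $V$ be an $n$-plane and $\ell=\Lambda+\bq(V^\perp,0,1)$. For unit vectors $e\in V^\perp$ and $\phi\in C_c^1(B_1)$,
\begin{equation}\label{eqn:weak}
\Big|\int\nabla\phi\cdot e\,d\mu\Big|\leq c\ell\int|\phi|+|\nabla\phi|\,d\mu.
\end{equation}
For every point $p$ and every $\theta<1$,
\begin{equation}\label{eqn:height}
\sup_{\Sigma\cap B_\theta}d_{p+V}^2+\int_{B_\theta}|\pi_{T_zM}-\pi_V|^2d\mu\leq c(\theta)\Big(\int_{B_1}d_{p+V}^2\,d\mu+\ell^2\Big).
\end{equation}
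\end{corollary}

\begin{proof}
It suffices to prove \eqref{eqn:weak} for $\phi\geq0$. In setting (I) use the inward fields $\phi(\pm e+2\kappa^{-1}\ell Z)$. In setting (II) use the tangential fields $\pm\phi\,(D\Phi\circ\Phi^{-1})e$.

Let $f=(e\cdot(z-p))^++\ell$ and $m\geq1$. Take $\phi=\zeta^2(f^m-\ell^m)$ in \eqref{eqn:weak}, with $\zeta$ a cutoff. Since $\ell\leq f$, Young's inequality gives
\[
\int\zeta^2f^{m-1}|\nabla f|^2d\mu\leq c\int(\zeta^2+|\nabla\zeta|^2)f^{m+1}d\mu.
\]
The case $m=1$ bounds the tilt. By \eqref{eqn:sobolev} we also get $\|\zeta^2f^{m+1}\|_{L^\chi}\leq cm\int(\zeta^2+|\nabla\zeta|^2)f^{m+1}$, and Moser iteration bounds $\sup f$.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $(\Omega_i,M_i)$ satisfy \eqref{eqn:hyp1} and \eqref{eqn:hyp2} with $\delta_i\to0$. Along a subsequence, $\Omega_i^0$ converges to a convex set which agrees in $B_1$ with some $K\times\R^k$. Locally in $B_1$ we have $\mu_i\to\haus^n\llcorner K$ and $\Sigma_i\to K$. Over compact subsets of $\sint K\cap B_1^n$, $M_i$ is eventually the multiplicity-one graph of a function $u_i$, and $u_i\to0$ in $C^1$.
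\end{lemma}

\begin{proof}
The limit domain contains a ball of radius $\kappa$ inside $B_1$. Almost every one of its normals in $B_1$ is a limit of normals, and so lies in $\R^n$. Its indicator function is therefore independent of $y$ in $B_1$.

A limit $\mu$ of the $\mu_i$ is supported in $K$. By \eqref{eqn:lower} it is non-zero and $\Sigma_i\to\spt\mu$. It gives no mass to $\del K$: in setting (I) by Allard's compactness theorem, and in setting (II) by the upper mass bound. In the interior the limit is stationary and integral. By the constancy theorem $\mu=m\haus^n\llcorner K$ for an integer $m\geq1$, and \eqref{eqn:hyp2} gives $m=1$. The last claim is Allard's regularity theorem.
\end{proof}

\begin{corollary}\label{cor:mass}
There is an $\eps_1>0$ with the following property. Suppose $M$ is $\eps_1$-flat in $B_r(z)$, and $0<s\leq r/2$. Suppose that for each $t\in[s,r/2]$ we are given a plane $V_t$ with $\bh(V_t,z,t),\bq(V_t^\perp,z,t)\leq\eps_1$. Then \eqref{eqn:mass} holds in $B_t(z)$ with $V=V_t$, for all such $t$.
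\end{corollary}

\begin{proof}
By iteration it is enough to treat $t\in[r/4,r/2]$. Rescale, and apply Lemma \ref{lem:compact} to a sequence of counterexamples with $\eps_1\to0$. The planes $V_t$ converge to the plane spanned by $K$. So $\mu(B_t)/\haus^n(V_t\cap\Omega\cap B_t)\to1$, a contradiction.
\end{proof}

In the same way, \eqref{eqn:height} and Lemma \ref{lem:compact} show that under the hypotheses of Theorem \ref{thm:main}, with $\delta$ small,
\begin{equation}\label{eqn:start}
M\text{ is $c\delta$-flat in }B_{1/16}(z)\text{ for every }z\in\Sigma\cap B_{3/4}.
\end{equation}

\section{Eigenvalues and the linearized operator}\label{sec:linear}

Let $K\subset\R^n$ be convex with non-empty interior. We call $v\in W^{1,2}(K\cap B_r)$ \emph{Neumann harmonic} if $\int_KDv\cdot D\phi=0$ for all $\phi\in C_c^1(B_r)$. Since $K$ is Lipschitz, De Giorgi--Nash--Moser theory shows that $v$ is continuous up to $\del K$ and obeys the local $L^\infty$--$L^2$ estimate.

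If $K$ is a cone, $v$ is a sum of homogeneous Neumann harmonic functions, whose degrees form a discrete subset of $[0,\infty)$ \cite[Lemma 5.2]{EL}. The terms are orthogonal in $L^2(K\cap B_s)$ for each $s\leq r$, and so are their gradients. The next statement is a known Lichnerowicz-type bound; compare \cite{Maz} and \cite[Theorem 5.1]{EL}. We include a proof because we need the equality case with no smoothness of $K$.

\begin{prop}\label{prop:linear}
Let $K$ be a convex cone with non-empty interior. Every homogeneous Neumann harmonic function of degree $\gamma\in(0,1]$ has the form $b\cdot x$ with $b\in L(K)$.

Let $\alpha(K)\in(0,1]$ be the largest number such that no degree lies in $(1,1+\alpha(K))$. If $v$ is Neumann harmonic in $K\cap B_{1/2}$ and $|v|\leq1$, there is a $b\in L(K)$ with $|b|\leq c(K)$ and
\[
|v(x)-v(0)-b\cdot x|\leq c(K)|x|^{1+\alpha(K)}\qquad\text{on }K\cap B_{1/4}.
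\]
\end{prop}

\begin{proof}
The second claim follows from the first, the expansion, and the $L^\infty$--$L^2$ estimate. For the first, let $dg=e^{-|x|^2/2}dx$ and $\mathcal L=\Delta-x\cdot D$. Homogeneity gives $\int_KDv\cdot D\phi\,dg=\gamma\int_Kv\phi\,dg$ for all $\phi\in W^{1,2}(K,dg)$.

Exhaust $\sint K$ by smooth, compact, convex sets $K_j$. Solve $v_j-\mathcal Lv_j=(1+\gamma)v$ in $K_j$ with Neumann data. The pairs $(v_j,Dv_j)1_{K_j}$ are bounded in $L^2(dg)$. Any weak limit solves the same problem on $K$, so it is $(v,Dv)$. The energy identity shows that the convergence is strong. Bochner's formula and the convexity of $K_j$ give
\[
\int_{K_j}|D^2v_j|^2+|Dv_j|^2\,dg\leq\int_{K_j}(\mathcal Lv_j)^2\,dg.
\]
In the limit, $\int|D^2v|^2dg\leq(\gamma^2-\gamma)\int v^2dg\leq0$. Thus $v=b\cdot x$, and the Neumann condition gives $b\in L(K)$.
\end{proof}

\section{Excess decay}\label{sec:decay}

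We prove decay over one scale, in either setting. The domain need only be close to a cone, and its distance from the cone need not be small compared to the height.

\begin{prop}\label{prop:decay}
Let $C=K\times\R^k$ be a closed convex cone with non-empty interior, and $0<\alpha<\alpha(K)$. There are $\delta_0>0$, $c_0$, and a dyadic $\theta<1/4$, depending on $C,\alpha$, with the following property. Suppose $0\in\Sigma$ and $M$ is $a$-flat in $B_1$ over $V$, where $V^\perp\subset L(C)$ and $0<a\leq\delta_0$. Suppose also that
\[
d_H(\Omega^0\cap\overline{B_1},C\cap\overline{B_1})<\delta_0,\qquad\Lambda+\bq(V^\perp,0,1)\leq\delta_0a.
\]
Then there is a plane $V'$ with $V'^\perp\subset L(C)$, $|\pi_{V'}-\pi_V|\leq c_0a$, and $\bh(V',0,\theta)\leq\theta^\alpha a$.
\end{prop}

The proof rests on a blow-up lemma, in which $K$ need not be a cone.

\begin{lemma}\label{lem:blowup}
In Lemma \ref{lem:compact}, suppose that $|y|\leq a_i$ on $\Sigma_i$, where $0<a_i\to0$, and that $\Lambda_i+\bq_i(\{0\}\times\R^k,0,1)=o(a_i)$. Then along a subsequence there is a continuous $v:K\cap B_1^n\to\R^k$, Neumann harmonic in each smaller ball, such that
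\[
y_i/a_i\to v(x)\qquad\text{whenever }\Sigma_i\ni(x_i,y_i)\to(x,0)\in B_1.
\]
\end{lemma}

\begin{proof}
Fix $\theta<1$. By \eqref{eqn:height}, the functions $u_i/a_i$ are eventually bounded in $W^{1,2}$ on each compact subset of $\sint K\cap B_\theta$, with a bound independent of the subset. So they subconverge on such sets, weakly in $W^{1,2}$ and strongly in $L^2$, to some $v\in W^{1,2}(K\cap B_\theta)$.

Apply \eqref{eqn:weak} to a function $\phi(x)$, cut off in $y$ away from $\Sigma_i$, and divide by $a_i$. The right side tends to $0$. By Cauchy--Schwarz and \eqref{eqn:height}, the part of the left side coming from $N_\tau=\{d_{\del K}<\tau\}\cap\spt\phi$ is at most $c(\phi)\mu_i(N_\tau)^{1/2}$. This tends to $0$ as $i\to\infty$ and then $\tau\to0$. On the graphical part, $\nabla\phi\cdot e=D\phi\cdot D(u_i\cdot e)+O(|Du_i|^2)$. Hence $v$ is Neumann harmonic, and so continuous.

Finally apply \eqref{eqn:height} in a small ball $B_r(x_i,y_i)$, with $p=(0,a_iv(x))$. Since $|y|\leq a_i$ and no mass concentrates on $\del K$, we obtain
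\[
\limsup_i|y_i/a_i-v(x)|^2\leq cr^{-n}\int_{K\cap B_r(x)}|v-v(x)|^2.
\]
Now let $r\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Rotations of $L(C)$ preserve $C$, so we may take $V=\R^n$. Consider a sequence of counterexamples with $\delta_0\to0$. Lemma \ref{lem:blowup} gives $v$ with $|v|\leq1$ and $v(0)=0$. By Proposition \ref{prop:linear} there is a matrix $B$, with rows in $L(K)$ and $|B|\leq c(K)$, such that $|v-Bx|\leq\theta^{1+\alpha}/2$ on $K\cap\overline{B_\theta}$. Here $\theta$ is fixed in advance in terms of $K,\alpha$. The planes $V_i'=\graph(a_iB)$ then satisfy the conclusion for large $i$.
\end{proof}

\section{Regularity}

We prove the three parts of Theorem \ref{thm:main} in turn. For the first two we are in setting (I). Part (1) rests on the following statement.

\begin{theorem}[Flatness persists]\label{thm:persist}
For each $\eps>0$ there is a $\delta>0$ so that if $0\in\Sigma$ and $M$ is $\delta$-flat in $B_1$, then $M$ is $\eps$-flat in $B_r$ for all $r\leq1/2$.
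\end{theorem}

\begin{proof}
Let $f(r)=\min_V\max\{\bh(V,0,r),\bq(V^\perp,0,r)\}$, so that $f(s)\leq(r/s)f(r)$ for $s\leq r$. Call a sequence \emph{bad} if $M_i$ is $\delta_i$-flat in $B_1$ over $V_i$, with $\delta_i\to0$, $V_i\to V$ and $\Omega_i^0\to\Omega_\infty$, while $\sup_rf_i(r)>\eps_0$ for some $\eps_0>0$. By Corollary \ref{cor:mass} it suffices to show that no sequence is bad. Suppose otherwise, and choose one for which $L=L(\Omega_\infty)$ has the largest possible dimension.

\emph{Step 1: no new splitting appears.} Rescaling by radii which tend to $0$ slowly gives another bad sequence, by Corollary \ref{cor:mass}. Its limit domain contains $T_0\Omega_\infty$, which contains $L+V^\perp$ by Lemma \ref{lem:compact}. By maximality $V^\perp\subset L$. Set
\[
h_i(r)=\min\{\bh_i(V',0,r):V'^\perp\subset L\},\qquad q_i=\bq_i(L,0,1).
\]
Then $h_i(1)\to0$, $q_i\to0$, and $f_i\leq\max\{h_i,q_i\}$. For $0<\eta<\min\{\eps_0,\eps_1\}$ let $r_i(\eta)=\sup\{r:h_i(r)>\eta\}$. For large $i$ this is positive, and it tends to $0$.

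Any subsequential limit of $\Omega_i^0/r_i(\eta)$ contains $\Omega_\infty$. We claim that for some $\eta$, some such limit $\Omega_*$ has $L(\Omega_*)=L$. If not, take $\eta_j\to0$, and rescale $M_{i_j}$ by $2r_{i_j}(\eta_j)$ for suitable large $i_j$. By Corollary \ref{cor:mass} this is a bad sequence. Its limit domain contains a subspace of dimension $\dim L+1$, which contradicts maximality. Fix such an $\eta$ and such a subsequence, and write $r_i=r_i(\eta)$.

\emph{Step 2: most scales are conical.} The closed convex cones $C$ with $\Omega_\infty\subset C\subset\Omega_*$ form a compact family, and each has $L(C)=L$. For each of them Proposition \ref{prop:decay} provides a $\delta_0$-neighborhood in the space of convex sets. Cover the family by finitely many of these. Call a dyadic radius $r\in(r_i,1/2]$ \emph{good} if $\Omega_i^0/r$ lies in one of them.

There is a $\sigma>0$ such that, for large $i$, $r$ is good whenever the Gaussian measures of $\Omega_i^0/r$ and $2\Omega_i^0/r$ differ by less than $\sigma$. Otherwise we would get a limit $\Omega'$ outside our neighborhoods, with $\Omega_\infty\subset\Omega'\subset\Omega_*$ and $\Omega'=2\Omega'$, and this is a cone of the family. The Gaussian measure of $\Omega_i^0/r$ is bounded and monotone in $r$. So at most $J$ dyadic radii in $(r_i,1/2]$ fail to be good, with $J$ independent of $i$.

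\emph{Step 3: iteration.} Fix a large $i$. Put $s_0=1/2$ and $a_0=h_i(1/2)+(q_i+\Lambda_i)^{1/2}+1/i$. Suppose $s_j>r_i$ and $h_i(s_j)\leq a_j$, with $a_0\leq a_j\leq2^Ja_0$. By Corollary \ref{cor:mass}, $M_i$ is $a_j$-flat in $B_{s_j}$ over a plane realizing $h_i(s_j)$. If $s_j$ is good, apply Proposition \ref{prop:decay} and take $s_{j+1}=\theta s_j$, $a_{j+1}=a_j$. If not, take $s_{j+1}=s_j/2$, $a_{j+1}=2a_j$. In both cases $h_i(s_{j+1})\leq a_{j+1}$, and the second case occurs at most $J$ times.

Only finitely many values of $\theta$ are used. So $h_i(r)\leq c'a_0$ for all $r\geq r_i/2$, with $c'$ independent of $i$. As $a_0\to0$, this contradicts the definition of $r_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Fix a small $\eps>0$, and write $d=d_{\del\Omega}$. By \eqref{eqn:start} and Theorem \ref{thm:persist}, $M$ is as flat as we wish in every $B_r(z)$ with $z\in\Sigma\cap B_{3/4}$ and $r\leq1/32$, over some plane $V_{z,r}$. For small $\delta$, Lemma \ref{lem:compact} then gives the following.
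\begin{itemize}
\item[(a)] $|\pi_{V_{z,r}}-\pi_{V_{z',r'}}|\leq\eps$ if $|z-z'|\leq r/2$ and $r/8\leq r'\leq r$.
\item[(b)] If $r\leq d(z)$, then $M\llcorner B_{r/2}(z)$ is a multiplicity-one $C^1$ graph over $V_{z,r}$ with slope at most $\eps$.
\item[(c)] $\mu(B_r(z)\setminus\del\Omega)\geq r^n/c\geq\mu(B_r(z))/c'$.
\end{itemize}
By (b) and Allard's theorem, $\Sigma^\circ=\Sigma\setminus\del\Omega$ is $C^{1,\beta}$ in $B_{3/4}$. By (c) it is dense in $\Sigma\cap B_{3/4}$, and the density theorem for Radon measures gives $\mu(\del\Omega\cap B_{3/4})=0$. It remains to build a chart at a point $z_0\in\Sigma\cap\del\Omega\cap B_{1/2}$. We work in a small neighborhood of $z_0$.

\emph{Step 1: smoothing.} Cover $\Sigma^\circ$ by balls $B_j=B_{d(z_j)/100}(z_j)$, with $z_j\in\Sigma^\circ$, so that the $4B_j$ have bounded overlap. Take $\varphi_j\geq0$ supported in $4B_j$, summing to $1$ on $\bigcup2B_j$, with $|D^m\varphi_j|\leq c_md^{-m}$. Let $\pi_j$ be the normal projection of $\Sigma$ at $z_j$. Let $Q(z)$ be the rank $k$ orthogonal projection nearest to $\sum\varphi_j(z)\pi_j$. Define $\tilde\Sigma\subset\bigcup2B_j$ as the zero set of
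\[
\Gamma(z)=Q(z)\sum_j\varphi_j(z)\pi_j(z-z_j).
\]
On $2B_j$ this is the zero set of $\pi_j\Gamma$, which by (b) is $c\eps$-close to $\pi_j(z-z_j)$ in the scale-invariant $C^2$ norm. So $\tilde\Sigma$ is a smooth graph there, with curvature at most $c\eps/d$. The nearest point projection $\Sigma^\circ\to\tilde\Sigma$ is onto, moves points by at most $c\eps d$, and has derivative $c\eps$-close to the inclusion. It therefore extends, by the identity on $\del\Omega$, to a bi-Lipschitz map from $\Sigma$ to the closure of $\tilde\Sigma$. It suffices to build a chart for this closure. For $z,z'\in\tilde\Sigma$ we have
\begin{equation}\label{eqn:tilt}
|\pi_{T_z\tilde\Sigma}-\pi_{T_{z'}\tilde\Sigma}|\leq c\eps R,\qquad R=\frac{|z-z'|}{\min\{d(z),d(z')\}}.
\end{equation}
If $R\leq10^{-3}$ this is the curvature bound. Otherwise chaining (a) bounds the left side by $c\eps(1+\log^+R)$.

\emph{Step 2: an inward flow.} Let $G_t$ be the flow on $\tilde\Sigma$ of $\xi(z)=\pi_{T_z\tilde\Sigma}Z(z_0)$. Note that $|\xi|\leq2$. If $\bar z\in\del\Omega$ is nearest to $z$, then $\nu=(\bar z-z)/d(z)$ is a normal at $\bar z$. Flatness at scale $4d(z)$, with (a) and (b), gives $|\pi^\perp_{T_z\tilde\Sigma}\nu|\leq c\eps$. By \eqref{eqn:convex}, $\xi\cdot\nu\leq-\kappa/8$. So $d$ grows at rate at least $\kappa/8$ along the flow.

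Let $\rho=|z-z'|$. For $t\leq\rho/8$, the distance $|G_tz-G_tz'|$ lies in $[\rho/2,2\rho]$. For later times its logarithmic derivative is at most $c\eps/t$ in absolute value, by \eqref{eqn:tilt}. Hence for all small $t\geq0$,
\begin{equation}\label{eqn:holder}
c^{-1}|z-z'|^{1+c\eps}\leq|G_tz-G_tz'|\leq c|z-z'|^{1-c\eps}.
\end{equation}
In particular $G_t$ extends to the closure of $\tilde\Sigma$.

\emph{Step 3: the chart.} Let $T(p)\leq8d(p)/\kappa$ be the time taken by the backward trajectory from $p\in\tilde\Sigma$ to reach $\del\Omega$. Suppose $T(p)\leq T(p')$, and write $p=G_{T(p)}z$, $p'=G_{T(p)}z'$ with $z\in\del\Omega$. Then
\[
T(p')-T(p)=T(z')\leq c|z-z'|\leq c|p-p'|^{1/(1+c\eps)}.
\]
Fix a small $s>0$. By \eqref{eqn:holder}, $G_s$ maps a neighborhood of $z_0$ in the closure of $\tilde\Sigma$ onto a neighborhood of $G_sz_0$ in $\{T\geq s\}$. Choose smooth coordinates $(b,t)\in\R^{n-1}\times\R$ near $G_sz_0$ in which $\xi=\del_t$. Then $T(b,t)=T(b,0)+t$, so $(b,t)\mapsto(b,T-s)$ is a bi-H\"older map of $\{T\geq s\}$ onto an open subset of a half-space. Its composition with $G_s$ is the chart. The exponents are at least $1-c\eps\geq\beta$ when $\eps$ is small.
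\end{proof}

\vspace{3mm}

Part (2) needs three lemmas. The first is a boundary version of the usual maximum principle for varifolds; compare the appendix of \cite{DGS}. We call a vector $p$ \emph{strictly inward} at $z$ if $p\cdot\nu<0$ for every normal at $z$. At interior points this is no condition.

\begin{lemma}\label{lem:max}
Let $f$ be $C^2$. Suppose $f|_\Sigma$ has a local maximum at $z$, and $Df(z)$ is strictly inward. Then $\tr_SD^2f(z)\leq\Lambda|Df(z)|$ for some $n$-plane $S\perp Df(z)$.
\end{lemma}

\begin{proof}
We may assume the maximum is strict and $f(z)=0$. Suppose the claim fails. By compactness of the Grassmannian, for $\lambda$ large we have $\tr_SD^2f+\lambda|\pi_SDf|^2>\Lambda|Df|$ near $z$, for all $n$-planes $S$. Let $\gamma(t)=e^{\lambda t}((t+\eta)^+)^2$ with $\eta>0$ small. The field $X=\gamma(f)Df$ can be cut off to a small ball about $z$, in such a way that the cutoff varies only where $X$ vanishes near $\Sigma$. The result is inward, and $\mathrm{div}_MX>\Lambda|X|$ on the part of $\Sigma$ near $z$ where $f>-\eta$. This contradicts \eqref{eqn:fb}.
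\end{proof}

\begin{lemma}\label{lem:twopoint}
Let $F$ be $C^2$ near $(z,z')$, and suppose $F|_{\Sigma\times\Sigma}$ has a local maximum there. Suppose $p=D_zF$ and $p'=D_{z'}F$ are strictly inward at $z$ and $z'$. Then there are $n$-planes $S\perp p$ and $S'\perp p'$ such that, for all orthonormal bases $v_i$ of $S$ and $v_i'$ of $S'$,
\[
\sum_{i=1}^nD^2F[(v_i,v_i')]\leq\Lambda(|p|+|p'|).
\]
Here $Q[v]$ denotes the value of a quadratic form $Q$ at $v$.
\end{lemma}

\begin{proof}
Apply the theorem on sums \cite[Theorem 3.2]{CIL} to the zero functions on two copies of the locally compact set $\Sigma$. For each $\eta>0$ it gives quadratic forms with $Q\oplus Q'\geq D^2F-\eta\,\mathrm{Id}$ and the following property. There are $z_j\in\Sigma$, $p_j$, $Q_j$ converging to $z,p,Q$ such that
\[
p_j\cdot v+\tfrac12Q_j[v]\leq o(|v|^2)\qquad\text{as }v\to0\text{ with }z_j+v\in\Sigma,
\]
and likewise for $z',p',Q'$. For large $j$, $p_j$ is strictly inward at $z_j$. Apply Lemma \ref{lem:max} to $p_j\cdot v+\frac12Q_j[v]-|v|^2/j$ and let $j\to\infty$. This gives $S\perp p$ with $\tr_SQ\leq\Lambda|p|$, and similarly $S'$. The sum in the statement is at most $\tr_SQ+\tr_{S'}Q'+2n\eta$. Let $\eta\to0$ along a sequence for which the planes converge.
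\end{proof}

In higher codimension $S$ and $S'$ need not be close to each other. The next lemma chooses bases that compensate for this.

\begin{lemma}\label{lem:coupling}
Let $S,S'$ be $n$-planes in an orthogonal sum $\R\tau\oplus T_1\oplus T_2$, where $|\tau|=1$, $\dim T_1=n-1$ and $\dim T_2=k-1$. They have orthonormal bases whose differences $b_i=v_i-v_i'$ satisfy
\[
\sum_i|\pi_{T_1}b_i|^2\leq c\sum_i|\pi_{T_2}b_i|^2,\qquad\sum_i\big((\tau\cdot b_i)^2+|\pi_{T_2}b_i|^2\big)\geq\frac1{16}.
\]
\end{lemma}

\begin{proof}
Suppose one plane, say $S$, contains a unit vector $v_1$ with $|\pi_{T_2}v_1|\geq1/4$. Complete it to a basis, and take any basis of $S'$ with $\pi_{T_2}v_1\cdot\pi_{T_2}v_1'\leq0$. Then $|\pi_{T_2}b_1|\geq1/4$, and both claims hold.

Otherwise let $P=\R\tau\oplus T_1$, and let $R$ be the reflection across $\tau^\perp$. By polar decomposition, $S$ and $RS'$ are the images of isometries $J,J':P\to P\oplus T_2$ of the form
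\[
J=(\sqrt{\mathrm{Id}-G^TG},\,G),\qquad J'=(\sqrt{\mathrm{Id}-G'^TG'},\,G'),\qquad\|G\|,\|G'\|\leq1/4.
\]
Take an orthonormal basis $e_1=\tau,e_2,\dots,e_n$ of $P$, and set $v_i=Je_i$, $v_i'=RJ'e_i$. Then $\sum|\pi_{T_2}b_i|^2=|G-G'|^2$. The square root above is a Lipschitz function of $G$ on $\{\|G\|\leq1/4\}$, which gives the first claim. The second holds because $\tau\cdot b_1\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Put $a=E^{1/2}$, which we may assume is positive by increasing $\Lambda$. The space $W(\Phi(w))=D\Phi(w)(\{0\}\times\R^k)$ is orthogonal to every normal at $\Phi(w)$. By Gram--Schmidt, choose orthogonal matrices $O(z)$ taking $W(z)$ to $\{0\}\times\R^k$, with $O(0)=\mathrm{Id}$ and $|DO|\leq ca$. Let $O_r$ be the mollification of $O$ at scale $r$. For $z,z'\in B_{3/4}$ with $r=|z-z'|\leq1/8$, define the horizontal and vertical separations by
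\[
(X,Y)(z,z')=O_r(z)(z-z')\in\R^n\times\R^k.
\]
They are smooth off the diagonal, and for $|v|,|v'|\leq1$,
\begin{equation}\label{eqn:XY}
\begin{gathered}
|(X,Y)-O(z)(z-z')|\leq car^2,\qquad|D^2(X,Y)|\leq ca,\\
|D(X,Y)(v,v')-O(z)(v-v')|\leq car.
\end{gathered}
\end{equation}
By \eqref{eqn:height}, $|Y|\leq c_1a$ when $z,z'\in\Sigma$.

Let $\omega(t)=t-t^{3/2}/3$, $\Psi(z,z')=2+|Z(z)|^2+|Z(z')|^2\in[2,10]$, and $c_2=32^2c_1$. Fix $z_0\in\Sigma\cap B_{2/3}$ and define
\[
F(z,z')=|Y|-Aa\,\omega(|X|)\Psi-c_2a\big(|z-z_0|^2+|z'-z_0|^2\big).
\]
We will take $A\geq c_2$ large, and then $\delta$ small in terms of $A$. Constants $c$ do not depend on $A$.

We claim that $F\leq0$ on $(\Sigma\cap\overline{B_{1/16}(z_0)})^2$. Suppose instead that $F$ has a positive maximum at $(z,z')$, and write $t=|X|$. Then
\begin{equation}\label{eqn:atmax}
Aat+c_2a\big(|z-z_0|^2+|z'-z_0|^2\big)<|Y|\leq c_1a.
\end{equation}
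So $t\leq c_1/A$ and $z,z'\in B_{1/32}(z_0)$. Rotate space so that $O(z)=\mathrm{Id}$.

\emph{Case 1: $|Y|\leq t$.} Now $0<r\leq2t$, and $F$ is smooth near $(z,z')$. Let $\xi=X/t$ and $e=Y/|Y|$, regarded as vectors in $\R^{n+k}$, and let $s=Aa\,\omega'(t)\Psi\leq1$. By \eqref{eqn:XY},
\begin{align*}
p=D_zF&=e-s\xi+2Aa\,\omega(t)Z(z)+2c_2a(z_0-z)+O(at),\\
p'=D_{z'}F&=-e+s\xi+2Aa\,\omega(t)Z(z')+2c_2a(z_0-z')+O(at).
\end{align*}
Let $\nu$ be a normal at $z$. We have $|e\cdot\nu|\leq cat$. By \eqref{eqn:convex}, \eqref{eqn:XY} and \eqref{eqn:atmax}, we also have $-\xi\cdot\nu\leq cat$ and $c_2a(z_0-z)\cdot\nu\leq cat$. Hence $p\cdot\nu\leq cat-Aa\kappa t/2<0$ for $A$ large. At $z'$ the vertical part of a normal is $O(at)$, and the same estimate holds for $p'$. So Lemma \ref{lem:twopoint} gives planes $S,S'$ for which
\begin{equation}\label{eqn:upper}
\sum_iD^2F[(v_i,v_i')]\leq ca
\end{equation}
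for all orthonormal bases.

We now bound this sum from below. Decompose $(e-s\xi)^\perp=\R\tau\oplus T_1\oplus T_2$, where
\[
\tau=\frac{\xi+se}{\sqrt{1+s^2}},\qquad T_1=\R^n\cap\xi^\perp,\qquad T_2=(\{0\}\times\R^k)\cap e^\perp.
\]
For unit vectors $v,v'$ let $\dot b=D(X,Y)(v,v')$. Using $|Y|\leq t$, $0\leq\omega'\leq1$ and $\omega''=-1/(4\sqrt t)$, we compute
\begin{equation}\label{eqn:hessian}
\frac{D^2F[(v,v')]}{Aa}\geq\frac{|\pi_{T_2}\dot b|^2}{Aa\,t}-\frac{10|\pi_{T_1}\dot b|^2}{t}+\frac{(\xi\cdot\dot b)^2}{2\sqrt t}-c.
\end{equation}
For any fixed $\Gamma$, we may replace $1/(Aa)$ on the right by $\Gamma$ once $\delta$ is small.

By \eqref{eqn:atmax}, both $p$ and $-p'$ lie within $c\sqrt t$ of $e-s\xi$. So rotations of size $c\sqrt t$ carry $S$ and $S'$ into $(e-s\xi)^\perp$. Apply Lemma \ref{lem:coupling} to the rotated planes, and rotate the bases back. The resulting bases have $|\dot b_i-b_i|\leq c\sqrt t$. Also $(\xi\cdot b_i)^2\geq(\tau\cdot b_i)^2/2$. With $\Gamma=\Gamma(n,k)$ large, \eqref{eqn:hessian} gives
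\[
\frac1{Aa}\sum_iD^2F[(v_i,v_i')]\geq\sum_i\Big(\frac{\Gamma|\pi_{T_2}b_i|^2}{2t}-\frac{20|\pi_{T_1}b_i|^2}{t}+\frac{(\tau\cdot b_i)^2}{8\sqrt t}\Big)-c\geq\frac1{128\sqrt t}-c.
\]
Comparing with \eqref{eqn:upper} we get $t\geq1/c$. This contradicts $t\leq c_1/A$ for large $A$, which we now fix.

\emph{Case 2: $m:=|Y|>t$.} Now $|z-z'|\leq2m$. For $z''\in\Sigma\cap B_{1/32}(z)$ we have $F(z,z'')\leq F(z,z')$. Together with \eqref{eqn:XY} and \eqref{eqn:atmax} this gives
\[
|\pi_{W(z)}(z''-z)|\leq m+cAa|z''-z|+c_2a|z-z_0|^2\leq2m+cAa|z''-z|.
\]
Put $\rho=m/\sqrt a\leq c_1\sqrt a$. For small $\delta$ and all $\sigma\in[\rho,1/32]$ we have $\bh(W(z)^\perp,z,\sigma)\leq3\sqrt a$ and $\bq(W(z),z,\sigma)\leq ca$. By \eqref{eqn:start} and Corollary \ref{cor:mass}, $M$ is $3\sqrt a$-flat in $B_\rho(z)$ over $W(z)^\perp$.

Suppose this case occurs for a sequence with $a\to0$. Rescale $B_\rho(z)$ to $B_1$. Since $a=o(\sqrt a)$, Lemma \ref{lem:blowup} applies with height $3\sqrt a$. The image of $z$ shows that $v(0)=0$. The image of $z'$ lies within $2\sqrt a$ of the origin and has height at least $\sqrt a/2$, so $|v(0)|\geq1/6$. This contradiction proves the claim.

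Taking $z=z_0$ in the claim, and using \eqref{eqn:height} for distant pairs, we find $|y-y'|\leq ca|z-z'|$ on $\Sigma\cap B_{2/3}$ in the original coordinates. The same then holds on $\Phi^{-1}(\Sigma)\cap B_{5/8}$. This set is therefore the graph of a function $u$ on a subset of $K$, with $|u|_{C^{0,1}}\leq ca$. Within the connected set $\sint K\cap B^n_{1/2}$, the domain of $u$ is closed, and it is non-empty by Lemma \ref{lem:compact}. It is open by invariance of domain, since $\Sigma^\circ$ is an $n$-manifold. Taking closures, $u$ is defined on all of $K\cap B^n_{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
We are in setting (II), with $\Omega^0=\bigcap_jH_j$. Fix $z=\Phi(w)\in\Sigma\cap B_{3/4}$. Let $d_j=d(w,\del H_j)$ and
\[
I(r)=\{j:d_j<3r\},\qquad L(r)=D\Phi(w)\bigcap_{j\in I(r)}\del H_j.
\]
The spaces $L(r)$ grow as $r$ decreases, and $\bq(L(r),z,r)\leq c\Lambda r$. Any plane with $V^\perp\subset L(r)$ is allowed in setting (II) for the ball $B_r(z)$.

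Given a small $\eta>0$, call $r$ good if $d_j\leq\eta r$ for all $j\in I(r)$. At most $J(K,\eta)$ dyadic radii are not good. If $r$ is good, then $C=\bigcap_{I(r)}H_j$ is a tangent cone of $\Omega^0$. After a rotation of size $c\Lambda$ taking $L(r)$ to $L(C)$, the model for $B_r(z)$ is within $c(\eta+\Lambda)$ of $C$ in $\overline{B_1}$. There are finitely many such $C$. So for small $\eta$ and $\delta$, the first hypothesis displayed in Proposition \ref{prop:decay} holds at all good radii.

Start from $s_0=1/32$, $V_0^\perp=D\Phi(w)(\{0\}\times\R^k)$ and $a_0=cE^{1/2}$. If $s_j$ is good, Proposition \ref{prop:decay} gives $V_{j+1}$, and we set $s_{j+1}=\theta s_j$, $a_{j+1}=\theta^\alpha a_j$. If not, we keep the plane and set $s_{j+1}=s_j/2$, $a_{j+1}=2a_j$. Inductively $V_j^\perp\subset L(s_j)$, $\bh(V_j,z,s_j)\leq a_j$, and
\[
a_0(s_j/s_0)^\alpha\leq a_j\leq4^Ja_0(s_j/s_0)^\alpha.
\]
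These bounds justify each step. The lower one gives $c\Lambda s_j\leq\delta_0a_j$, provided the constant in $a_0$ is large. For small $\delta$ the upper one gives $a_j\leq\delta_0$, and it gives \eqref{eqn:mass} through \eqref{eqn:start} and Corollary \ref{cor:mass}.

The planes converge to some $V_z$, with
\[
|\pi_{V_z}-\pi_{\R^n}|\leq cE^{1/2},\qquad\bh(V_z,z,r)\leq cE^{1/2}r^\alpha\quad\forall r\leq1/32.
\]
Allard's theorem applies at interior points. The last paragraph of the proof of (2) then produces the Lipschitz function $u$. At each $x$ there is a matrix $B_x$ with $|u(x')-u(x)-B_x(x'-x)|\leq cE^{1/2}|x'-x|^{1+\alpha}$. Each set $K\cap B_r(x)$ contains a ball of radius $r/c$, so $|B_x-B_{x'}|\leq cE^{1/2}|x-x'|^\alpha$. This is the $C^{1,\alpha}$ estimate.
\end{proof}

\section{Cones of least density}

Fix a closed convex cone $C\subset\R^{n+k}$ with non-empty interior. We deduce Theorem \ref{thm:density} from the following result. Its proof is a Gaussian form of the Heintze--Karcher comparison \cite{HK}.

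\begin{prop}\label{prop:cones}
Let $M\neq0$ be a stationary integral $n$-dimensional cone with free boundary in $C$. Then $\theta_M(0,1)\geq\Theta_C$. Equality holds if and only if $M=[V\cap C]$ for a plane $V$ with $V^\perp\subset L(C)$.
\end{prop}

\begin{proof}
Let $f=d_\Sigma^2/2$. Then $D^2f\leq\mathrm{Id}$ as distributions, and $|Df|^2=z\cdot Df=2f$ a.e. Let $p\in\sint C$ be a point of twice differentiability, and let $z\in\Sigma$ be nearest to $p$. The vector $Df(p)=p-z$ is strictly inward at $z$. If $z+v\in\Sigma$, then $f(p+v)\leq f(p)$. Apply Lemma \ref{lem:max} to the second-order Taylor polynomial of $v\mapsto f(p+v)$ minus $\eta|v|^2$, and let $\eta\to0$. We get an $n$-plane $S$ with $\tr_SD^2f(p)\leq0$, so $\Delta f(p)\leq k$. The singular part of $\Delta f$ is non-positive, so $\Delta f\leq k$ as measures in $\sint C$.

Since $z-Df(z)\in C$ a.e., the trace of $Df$ on $\del C$ satisfies $Df\cdot\nu\geq0$. Let $\phi=e^{-|z|^2/2-sf}$ and $I(s)=\int_C\phi$, for $s\geq0$. Integrating by parts,
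\[
-2(1+s)I'(s)=-\int_CD\phi\cdot Df\leq kI(s).
\]
So $(1+s)^{k/2}I(s)$ is non-decreasing. Its value at $s=0$ is $(2\pi)^{(n+k)/2}\Theta_C$.

By \eqref{eqn:lower}, the set $\Sigma\cap\overline{B_1}$ is $\haus^n$-rectifiable and its Minkowski content equals its measure \cite[Theorem 2.104]{AFP}. By scaling, the volume of $\{d_\Sigma<t\}\cap B_R$ divided by $\omega_kt^k$ is at most $cR^n$, and its upper limit as $t\to0$ is at most $\haus^n(\Sigma\cap B_R)$. Integrating in $t$ and $R$ gives
\[
\lim_{s\to\infty}(1+s)^{k/2}I(s)\leq(2\pi)^{k/2}\int_\Sigma e^{-|z|^2/2}d\haus^n\leq(2\pi)^{(n+k)/2}\theta_M(0,1).
\]
This proves the inequality.

If equality holds, then $M$ has multiplicity one and $\Delta f=k$ in $\sint C$. So $f$ is smooth there, and $|D^2f|^2=\Delta(|Df|^2/2)=k$. The entries of $D^2f$ are harmonic, so they are constant. As $|Df|^2=2f$, we get $f=|\pi_V^\perp z|^2/2$ on $C$ for some $n$-plane $V$. Hence $\Sigma=V\cap C$. The nearest point projection is $\pi_V$, so $C\subset\Sigma+V^\perp$. These two convex cones have the same density, so they coincide. The converse is immediate.
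\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Radial fields are tangential to $C$, so the usual monotonicity formula holds at $0$. By Proposition \ref{prop:sobolev} and Allard's compactness theorem, $M$ has a non-zero integral tangent cone at $0$, which again satisfies \eqref{eqn:fb}. Proposition \ref{prop:cones} gives the lower bound.

Now suppose $0\in\Sigma_i$ and $\theta_{M_i}(0,1)\to\Theta_C$. A limit $M$ is integral, satisfies \eqref{eqn:fb}, and contains $0$ in its support by \eqref{eqn:lower}. Its density ratio at $0$ is then constantly $\Theta_C$. So $M$ agrees in $B_1$ with its tangent cone, which is $[V\cap C]$ for some $V$ with $V^\perp\subset L(C)$. For large $i$, Theorem \ref{thm:main}(2) applies to $M_i$ in $B_{1/2}$.
\end{proof}

\section{Minimizers}\label{sec:minz}

A closed domain $\Omega$ in a smooth Riemannian manifold $N^{n+1}$ is of \emph{convex type} if near each point some $C^2$ chart identifies it with a convex set with non-empty interior. It is \emph{locally polyhedral} if these sets can be taken to be polyhedral cones. Let $P$ denote perimeter in $\sint\Omega$. We consider sets $U\subset\Omega$ which satisfy, for some $\Lambda$ and all small balls $B$,
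\begin{equation}\label{eqn:minz}
P(U;B)\leq P(U';B)+\Lambda|U\triangle U'|\qquad\text{whenever }U\triangle U'\subset\subset B.
\end{equation}
Minimizers have $\Lambda=0$, and isoperimetric regions satisfy \eqref{eqn:minz} by volume-fixing variations \cite[Example 21.3]{Mag}. Minimizing currents reduce locally to this case, as in \cite[Section 9]{EL}. Let $M=[\del^*U\cap\sint\Omega]$. Its support $\Sigma$ is the \emph{interface}.

A \emph{horizontal half-space} in a cone $C$ is a set $C\cap\{z\cdot e<0\}$ with $0\neq e\in L(C)$. A point $z\in\Sigma$ is \emph{regular} if some blow-up of $U$ at $z$ is a horizontal half-space in $T_z\Omega$. Otherwise it belongs to $\sing U$.

To apply our results, embed $N$ isometrically in some $\R^{n+k}$ and thicken $\Omega$ along the normal bundle of $N$. At small scales this gives a domain in $\cD(\kappa,\Lambda')$ with model $\Omega^0\times\R^{k-1}$ and with $\Lambda'$ small.

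\begin{lemma}\label{lem:minz}
$M$ has free boundary and bounded mean curvature in the thickened domain. Every blow-up sequence at $z\in\Sigma$ subconverges to a minimizer in $T_z\Omega$, with convergence of the perimeter measures and of the interfaces.
\end{lemma}

\begin{proof}
The part of an inward field $X$ normal to $N$ contributes at most $c\int|X|\,d\mu$ to $\delta M(X)$. So we may assume $X$ is tangent to $N$. Its flow $\phi_t$ maps $\sint\Omega$ into itself for $t>0$. The set $U'=\phi_t^{-1}(U)\cap\Omega$ satisfies
\[
P(U';B)\leq P(U;B)-t\,\delta M(X)+o(t),\qquad|U\triangle U'|\leq t\int|X|\,d\mu+o(t).
\]
Now \eqref{eqn:minz} gives \eqref{eqn:fb}.

The rest is the usual compactness argument; compare \cite[Section 2]{LV}. In a chart the rescaled domains $\Omega_i$ increase to $T_z\Omega$, and the metrics converge uniformly. Comparison with $U\setminus B$ bounds the perimeters, so a subsequence $U_i$ converges in $L^1_{loc}$ to some $U_\infty$. Let $U'$ agree with $U_\infty$ outside a compact subset of $B_R$. Glue $U'\cap\Omega_i\cap B_R$ to $U_i\setminus B_R$. For almost every such $R$, along a subsequence, this gives $\limsup P(U_i;B_R)\leq P(U';B_R)$. By lower semicontinuity $U_\infty$ is minimizing. Taking $U'=U_\infty$ shows that the measures converge. The interfaces then converge by \eqref{eqn:lower}.
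\end{proof}

It follows that Theorem \ref{thm:main} applies in a small ball about each regular point, with $\delta$ as small as we like. This proves the first assertion of Theorem \ref{thm:partial}. In a locally polyhedral domain part (3) applies, so our regular points are those of \cite{EL}.

We next classify low-dimensional cones, using two results from the literature.
\begin{itemize}
\item The interface of a minimizer in a convex set in $\R^3$ contains no point whose tangent cone is free of lines \cite[Theorem 1.1]{LV}.
\item A polyhedral cone $K$ with dihedral angles $\leq\pi/2$ has no homogeneous Neumann harmonic function of degree in $(1,2)$ \cite[Assertion $(P_n)$]{EL2}. Thus $\alpha_*(K)=1$.
\end{itemize}

\begin{lemma}\label{lem:classify}
Let $U$ be a minimizing cone in a convex cone $C\subset\R^{n+1}$, with $\Sigma\neq\emptyset$. Suppose that $n\leq2$, or that $n\leq6$ and $C$ is polyhedral with dihedral angles $\leq\pi/2$. Then $U$ is a horizontal half-space.
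\end{lemma}

\begin{proof}
We use induction on $n$. If $n=1$, then $\Sigma$ is a union of rays. Two adjacent rays at an angle less than $\pi$ can be shortened. So can a ray making an acute angle with an adjacent side of $C$. This leaves a line in $\R^2$, or a perpendicular ray in a half-plane.

Let $n\geq2$. By \cite{LV}, if $n=2$ then $C$ is $\R^3$, a half-space or a wedge. So $C$ is polyhedral in all cases. A tangent cone at a point $z\in\Sigma\setminus\{0\}$ splits off a line, so $z$ is regular by induction. In particular $\Sigma\setminus\{0\}$ is orthogonal to every facet of $C$ which it meets.

\emph{Step 1: the second fundamental form $A$ vanishes.} For $n=2$ this holds because the link is geodesic. Otherwise, near any $z\neq0$, $\Sigma$ is the graph of a function $u$ over a polyhedral cone $K$ with dihedral angles $\leq\pi/2$. By Theorem \ref{thm:main}(3), $u\in C^{1,3/4}$. Let $d_j$ be the distance to the faces of $K$ of codimension $j$. Reflection in a facet and interior estimates give $|D^2u|\leq cd_2^{-1/4}$.

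We claim that $D^2u$ is locally bounded where $d_3>0$. Center at a point with $d_2=0<d_3$, and write $\Sigma$ as a graph over its tangent plane. Then $K$ is locally a wedge and $|Du|\leq c|x|^{3/4}$. The equation reads $\int(Du-G)\cdot D\phi=0$, with $|G|\leq|Du|^3\leq c|x|^{9/4}$. Set
\[
\psi(r)^2=\min_{b\in L(K)}r^{-n-2}\int_{K\cap B_r}|Du-b|^2.
\]
For a Neumann harmonic function this quantity is non-decreasing in $r$, because $\alpha(K)=1$. Comparing $u$ with its Neumann harmonic replacement in $K\cap B_r$ gives $\psi(r/2)\leq\psi(r)+cr^{5/4}$. So $\psi$ is bounded, locally uniformly in the center. Reflection and interior estimates for $Du-b$ prove the claim.

Simons' inequality for cones \cite{Sim}, \cite[Appendix B]{Si:gmt} reads $|A|\Delta|A|+|A|^4\geq2|A|^2/|z|^2$. By reflection $\del_\nu|A|^2=0$ on the facets. Testing stability with $|A|\zeta$ therefore gives
\[
2\int_\Sigma|A|^2\zeta^2|z|^{-2}\leq\int_\Sigma|A|^2|\nabla\zeta|^2
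\]
for $\zeta$ compactly supported away from $0$ and from the faces of codimension $2$. By the claim and a logarithmic cutoff, it is enough that $\zeta$ vanish near $0$ and near the faces of codimension $3$. A cutoff at distance $\rho$ from the latter costs, locally, $c\rho^{-2}\int_{\{d_3<2\rho\}}d_2^{-1/2}\leq c\rho^{1/2}$. So the inequality holds for all radial $\zeta\in C_c^1(0,\infty)$. If $A\not\equiv0$ it says $2\int\zeta^2r^{n-5}dr\leq\int(\zeta')^2r^{n-3}dr$. The sharp Hardy constant is $(n-4)^2/4<2$, so $A\equiv0$.

\emph{Step 2: the planes are horizontal.} Away from $0$, each component of $\Sigma\cap\sint C$ is now $V\cap\sint C$ for a hyperplane $V$. If $n=2$, then $V$ meets each facet away from $0$, so $V^\perp\subset L(C)$.

Otherwise the facet normals satisfy $\nu_i\cdot\nu_j\leq0$ for $i\neq j$; see \cite[Section 2.2]{EL}. Suppose some $\nu_j\notin V$. The vector $v=\pi_V\nu_j$ is non-zero, since $V$ meets $\sint C$. Take $p\in V\cap\sint C$ not parallel to $v$. As $v\cdot\nu_j>0$, the ray $p+tv$ leaves $C$, through some facet $i$ and at a point other than $0$. By orthogonality $\nu_i\in V$. But then $v\cdot\nu_i=\nu_j\cdot\nu_i\leq0$, and the ray cannot leave through this facet. So again $V^\perp\subset L(C)$.

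Two distinct horizontal planes would cross in $\sint C\setminus\{0\}$, so there is only one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}(1) and (3)]
This is Federer's dimension reduction \cite[Appendix A]{Si:gmt}, arranged so that monotonicity is used only in cones. Let $S_\eps$ be the set of $z\in\Sigma$ such that $M$ is $\eps$-flat in no ball $B_r(z)$ with $r<\eps$. By Lemmas \ref{lem:compact} and \ref{lem:minz}, $\sing U=\bigcup_jS_{1/j}$. By Lemma \ref{lem:minz}, along a blow-up sequence every limit of points of $S_\eps$ is singular for the limit. At $\haus^s$-a.e.\ point of $S_\eps$, the upper $\haus^s_\infty$-density of $S_\eps$ is positive. Hence at $\haus^s$-a.e.\ singular point, some blow-up has a singular set of positive $\haus^s$ measure.

Suppose $\haus^s(\sing U)>0$ for some $s\geq0$. Among iterated blow-ups $(C,U')$ with the same property, choose one maximizing $\dim L(C)+\dim L'$. Here $L'\subset L(C)$ is the largest subspace of translations preserving $U'$. Neither dimension drops under blow-up. Blow up at a point $z$ as above. Since $z\in L(T_zC)$, maximality gives $z\in L(C)$. Monotonicity therefore holds at $z$, and the new minimizer is a cone. So we may assume $U'$ is a cone.

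A blow-up of $U'$ at $z$ is now invariant in the direction $z$. By maximality, $\haus^s$-a.e.\ singular point lies in $L'$. Thus $\dim L'\geq s$ and $0$ is singular. If $s>n-3$, or $s>n-7$ in case (3), we split off $L'$ and contradict Lemma \ref{lem:classify}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}(2)]
We use a vanishing calibration in the sense of Lawlor \cite{Law}; compare \cite{Vi}. In $\R^3\times\R$ let
\[
C=\{x_1,x_2,x_3\geq0,\ |y|\leq x_1+x_2+x_3\},\qquad U=C\cap\{y<0\}.
\]
With $t=y/|x|$, define
\[
\xi=\Big(\frac{2t}3\frac x{|x|},\ 1-\frac{t^2}3\Big)\quad\text{if }|t|<1,\qquad\xi=0\quad\text{otherwise}.
\]
Where $|t|<1$ we have $\mathrm{div}\,\xi=0$ and $|\xi|^2=1-\frac29t^2+\frac19t^4\leq1$. The field is tangent to the cone $\{|t|=1\}$, so it is weakly divergence-free. It is tangent to the facets $\{x_i=0\}$, and it vanishes near almost every point of the other two. On $\{y=0\}$ it is the unit normal of $U$. By the divergence theorem, $U$ minimizes relative perimeter.

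The interface contains $0$ and $L(C)=\{0\}$, so $0$ is singular. The same field calibrates $U\times\R^{n-3}$ in $C\times\R^{n-3}$, whose singular set contains $\{0\}\times\R^{n-3}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford Univ. Press, 2000.

\bibitem{AC} B. Andrews and J. Clutterbuck, \emph{Sharp modulus of continuity for parabolic equations on manifolds and lower bounds for the first eigenvalue}, Anal. PDE 6 (2013), 1013--1024.

\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021), 407--538.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

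\bibitem{DGS} G. De Philippis, C. Gasparetto and F. Schulze, \emph{A short proof of Allard's and Brakke's regularity theorems}, arXiv:2306.02490.

\bibitem{EL} N. Edelen and C. Li, \emph{Regularity of free boundary minimal surfaces in locally polyhedral domains}, Comm. Pure Appl. Math. 75 (2022), 970--1031; arXiv:2006.15441.

\bibitem{EL2} N. Edelen and C. Li, \emph{Sharp Neumann eigenvalue estimates and $C^2$ elliptic regularity in non-obtuse polyhedral domains}, arXiv:2608.17194.

\bibitem{Gr} M. Gr\"uter, \emph{Optimal regularity for codimension one minimal surfaces with a free boundary}, Manuscripta Math. 58 (1987), 295--343.

\bibitem{GJ} M. Gr\"uter and J. Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa 13 (1986), 129--169.

\bibitem{HK} E. Heintze and H. Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 451--470.

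\bibitem{HS} S. Hildebrandt and F. Sauvigny, \emph{Minimal surfaces in a wedge IV}, Calc. Var. Partial Differential Equations 8 (1999), 71--90.

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem{Law} G. R. Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. 91 (1991), no. 446.

\bibitem{LV} G. P. Leonardi and G. Vianello, \emph{A vertex-skipping property for almost-minimizers of the relative perimeter in convex sets}, arXiv:2401.14725.

\bibitem{LV2} G. P. Leonardi and G. Vianello, \emph{Free-boundary monotonicity for almost-minimizers of the relative perimeter}, arXiv:2407.05039.

\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge Univ. Press, 2012.

\bibitem{Maz} V. Maz'ya, \emph{Boundedness of the gradient of a solution to the Neumann--Laplace problem in a convex domain}, arXiv:0809.2514.

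\bibitem{MW} L. Mazurowski and T. Wang, \emph{Min-max theory for free boundary minimal hypersurfaces in locally wedge-shaped manifolds}, arXiv:2307.12953.

\bibitem{MS} J. H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{Sav} O. Savin, \emph{Viscosity solutions and the minimal surface system}, in Nonlinear analysis in geometry and applied mathematics, Part 2, Int. Press, 2018.

\bibitem{Si:cap} L. Simon, \emph{Regularity of capillary surfaces over domains with corners}, Pacific J. Math. 88 (1980), 363--377.

\bibitem{Si:gmt} L. Simon, \emph{Lectures on geometric measure theory}, Australian National Univ., 1983.

\bibitem{Sim} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968), 62--105.

\bibitem{Vi} G. Vianello, \emph{Minimality of free-boundary axial hyperplanes in high dimensional circular cones via calibration}, arXiv:2601.06601.

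\end{thebibliography}

\end{document}
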